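\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
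\DeclareMathOperator{\HT}{HT}

\title{Geometric restrictions on varieties whose approximation locus is described by the Brauer-Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth projective variety $X$ over a number field, we ask when the rational points can be dense in the Brauer-Manin set over all sufficiently large number fields. We show that a surface with this property is geometrically simply connected, or birationally ruled, or mapped birationally onto its image by the Albanese morphism. In particular, on every Enriques surface the Brauer-Manin obstruction fails to explain weak approximation over some finite extension. In arbitrary dimension we give a necessary condition on the $2$-forms of the finite \'etale covers of $X$. The results are unconditional. They rely on transcendental Brauer classes of the covers, evaluated at one place of good reduction.
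\end{abstract}

\section{Introduction}

Let $X$ be a smooth variety over a number field $k$, and let $S$ be a finite set of places. One would like to know for which $X$ the closure $\ol{X(k)}^S$ of $X(k)$ in the adelic points away from $S$ equals the projection $\pr_S(X(\A_k)^{\br})$ of the Brauer-Manin set. Take for instance $X=G/H$, where $G$ is semisimple and simply connected and has strong approximation away from $S$. By the work of Colliot-Th\'el\`ene and Xu \cite{CTX} and of de Vries and Zhang \cite{dVZ}, equality holds when $H$ is connected or commutative. Demarche \cite{Dem} showed that it can fail when $H$ is finite and non-commutative. In that case $H$ is the geometric fundamental group of $X$.

We study the same question for projective varieties, with $S=\infty$ the set of archimedean places. Say that $X$ \emph{satisfies} (BM) over a finite extension $K$ of $k$ if
\[
\ol{X(K)}^\infty=\pr_\infty\bigl(X(\A_K)^{\br}\bigr).
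\]
This is conjectured over every number field for rationally connected varieties (Colliot-Th\'el\`ene), for K3 surfaces (Skorobogatov), and for curves and abelian varieties (see \cite{Sto}).

In the opposite direction, Skorobogatov \cite{Sk99} found a counterexample among bielliptic surfaces. Harari \cite{Har} showed, under some further hypotheses, that a non-abelian geometric fundamental group prevents (BM). Abelian fundamental groups are less well understood, since descent along an abelian cover is already accounted for by the Brauer group. Particular Enriques surfaces violating (BM) were constructed in \cite{HS} and \cite{BBMPV}, and particular surfaces fibred over curves in \cite{CTPS}. This leaves open whether the failure is a feature of specially chosen equations. We show that it is forced by the geometry.

\begin{thm}[Theorem \ref{surfaces}]\label{intro1}
Let $X$ be a smooth projective geometrically integral surface over a number field $k$. Suppose that there is a finite extension $k'/k$ such that $X$ satisfies \textup{(BM)} over every finite extension of $k'$. Then at least one of the following holds:
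\begin{enumerate}
\item[(a)] $\ol X$ is simply connected;
\item[(b)] $\ol X$ is birational to the product of a curve and $\mathbb P^1$;
\item[(c)] the Albanese morphism of $\ol X$ is birational onto its image.
\end{enumerate}
\end{thm}

According to the conjectures above, none of the three cases can be removed: take a K3 surface, the product of an elliptic curve and $\mathbb P^1$, and an abelian surface.

A large part of Theorem \ref{intro1} comes from a result in any dimension. Let $a$ be the Albanese morphism of $\ol X$, and let $\pi\colon Y\to\ol X$ be a connected finite \'etale cover. Call a $2$-form $\theta$ on $Y$ \emph{horizontal} if, at a general point of $Y$, we have $\theta(\nu,-)=0$ for every tangent vector $\nu$ in the kernel of $d(a\pi)$.

\begin{thm}[Theorem \ref{forms}]\label{intro2}
Let $X$ be a smooth projective geometrically integral variety over $k$ which satisfies \textup{(BM)} over every finite extension of some finite extension $k'/k$. Then for every connected finite \'etale cover $\pi\colon Y\to \ol X$, every global $2$-form on $Y$ is the sum of a horizontal form and a form pulled back from $\ol X$. In particular, if $\Ho^1(X,\Oh_X)=0$, then
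\[
\Ho^0(Y,\Omega^2)=\pi^*\Ho^0(\ol X,\Omega^2).
\]
\end{thm}

For example, every finite extension of $k$ has a further finite extension over which (BM) fails when $X$ is
\begin{itemize}
\item any Enriques or bielliptic surface;
\item any surface with $\Ho^1(X,\Oh_X)=0$ which is not geometrically simply connected, such as a classical Godeaux surface;
\item any ramified cover of an abelian surface;
\item any quotient of a hyperk\"ahler variety by a free action of a nontrivial finite group.
\end{itemize}

As in \cite{Har}, our adelic points are obtained by changing a rational point at a single place $w$. This place can be taken above any prescribed place of good reduction. We need two points of $Y(K_w)$ which are distinguished by $\br Y_K$, while their images are not distinguished by any element of $\br X_{K_w}$.

Bright and Newton \cite{BN} discovered that $2$-forms give Brauer classes with non-constant evaluation at places of good ordinary reduction. Ambrosi, Newton and Pagano \cite{APN} extended this beyond the ordinary case. Those results produce adelic points outside the Brauer-Manin set. We have to stay inside it, so we must control all Brauer classes of $X$ at once, including those which appear when the field grows. This is done in \S\ref{albanese}. In \S\ref{disc} we show that on a $p$-adic polydisc a single point can imitate any zero-cycle, and we relate evaluation to $2$-forms through the Hodge-Tate map. The two theorems are proved in \S\ref{covers} and \S\ref{classification}. We do not assume finiteness of Brauer groups or of Tate-Shafarevich groups. In the last section we discuss the limits of the method.

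\section{Notation and preliminaries}

We use the following notation and conventions.
\begin{itemize}
\item From now on, varieties are smooth, projective and geometrically integral, over a field of characteristic $0$. We write $\ol X$ for the base change to an algebraic closure. Simple connectedness refers to the \'etale fundamental group.
\item $\Omega(X)=\Ho^0(X,\Omega^2)$, $\br X=\Ho^2_{\text{\'et}}(X,\mathbb G_m)$, and $\br_1X=\ker(\br X\to\br\ol X)$.
\item For an abelian group $M$, we write $M\{p\}$ for its $p$-primary torsion, $T_pM$ for its Tate module, $V_pM=T_pM\otimes\Q_p$, and $M^*=\Hom(M,\Q/\Z)$.
\item A $p$-adic field $F$ is a finite extension of $\Q_p$. It has ring of integers $\Oh_F$, absolute Galois group $\Gamma_F$ and invariant map $\inv_F\colon\br F\to\Q/\Z$. Its unramified extension of degree $N$ is $F_N$.
\item Two points $x,x'\in X(F)$ are \emph{Brauer equivalent over $F$} if $\beta(x)=\beta(x')$ for all $\beta\in\br X_F$.
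\item For a number field $K$, a finite place $w$ and $x,x'\in X(K)$, we write $\xi_w(x,x')$ for the adelic point equal to $x'$ at $w$ and to $x$ at all other places.
\end{itemize}

If $x$ and $x'$ are Brauer equivalent over $K_w$, then $\xi_w(x,x')\in X(\A_K)^{\br}$ by the reciprocity law applied to $x$. Brauer equivalence over a $p$-adic field $F$ persists over any finite extension $F'$, because $\inv_{F'}\beta(x)=\inv_F(\cores\beta)(x)$.

The group $\br\ol X$ does not change under extension of algebraically closed fields. The group $(\br\ol X)\{p\}$ is cofinitely generated, that is, of the form $(\Q_p/\Z_p)^r\oplus(\text{finite})$. The same holds for $(\br X)\{p\}$ when $X$ is defined over a $p$-adic field. In both cases the reason is the finiteness of $\Ho^2(-,\mu_p)$.

We will establish the failure of (BM) in the following precise form.

\begin{df}
A variety $X$ over a number field $k$ is \emph{defective} if the following holds for every finite extension $k'/k$ and every finite place $v$ of $k'$ at which $X_{k'}$ has good reduction. There are a totally imaginary finite extension $K/k'$, a place $w$ above $v$, and points $x,x'\in X(K)$ such that
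\[
\xi_w(x,x')\in X(\A_K)^{\br}\qquad\text{and}\qquad \pr_\infty\xi_w(x,x')\notin\ol{X(K)}^\infty .
\]
\end{df}

To deduce this from a hypothesis on $\ol X$, we may take $k'=k$. We may also replace $k$ by any finite extension and $v$ by a place above it.

Call a variety $X$ over a field $F$ \emph{prepared} if it has an $F$-point and
\[
\Pic\ol X=\Pic^0\ol X\oplus\Lambda\oplus\Z^\rho,
\]
where $\Lambda$ is finite and the last two summands are generated by line bundles on $X$. Since $\Pic^0\ol X$ is divisible, every variety becomes prepared over a finite extension. For a prepared variety we fix an Albanese morphism $a\colon X\to A$. We also fix the class $\tau\in\Ho^1(X,\mu)$ of a torsor of type $\Lambda\hookrightarrow\Pic\ol X$, where $\mu$ is the Cartier dual of $\Lambda$. These data are kept under extensions of $F$.

\begin{df}
Let $X$ be prepared. Two points $x,x'\in X(F)$ are \emph{adjacent} if $a(x)=a(x')$ and $\tau(x)=\tau(x')$ in $\Ho^1(F,\mu)$.
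\end{df}

We recall three known results.

\begin{thm}[{\cite[Theorem A(1) and \S3]{BN}}]\label{BN}
Let $F$ be a $p$-adic field. Let $\U$ be a smooth separated $\Oh_F$-scheme of finite type whose two fibres are geometrically irreducible. If $\beta\in\br\U_F$ vanishes on $\U(\Oh_{F'})$ for every finite extension $F'/F$, then $\beta\in\br\U$.
\end{thm}

The cited theorem says that $\beta$ has Swan conductor and residue zero along the special fibre. Thus $\beta$ extends over the generic point of that fibre, and then over $\U$ by purity \cite{Ces}. For proper $\U$ the result is due to Saito and Sato \cite{SS}.

Fix a basis of $\Z_p(1)$ over $\Cp$. For a smooth rigid space $V$ over $\Cp$, let $\lambda$ be the projection from the pro-\'etale site to the \'etale site. The inclusion $\widehat\Z_p\subseteq\widehat\Oh$ and the isomorphism $R^2\lambda_*\widehat\Oh\simeq\Omega^2(-2)$ of \cite[Proposition 3.23]{Sch} define a $\Z_p$-linear map
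\[
\HT\colon \Ho^2_{\text{pro\'et}}(V,\widehat\Z_p(1))\longrightarrow \Ho^0(V,\Omega^2),
\]
which is functorial in $V$. For a variety, the source is the usual \'etale cohomology group.

\begin{thm}[Faltings, see {\cite[\S3.3]{Sch}}]\label{HT}
If $V$ is a variety over a number field embedded in $\Cp$, then the image of $\HT\colon\Ho^2(\ol V,\Z_p(1))\to\Omega(V_{\Cp})$ spans $\Omega(V_{\Cp})$ over $\Cp$.
\end{thm}

Indeed, $\HT\otimes\Cp$ is an edge map of the Hodge-Tate spectral sequence, which degenerates.

\begin{thm}[{\cite[Theorem 3.11]{Sto}}]\label{Stoll}
Let $A$ be an abelian variety over a number field $K$, and let $\Sigma\subseteq A$ be a finite subscheme. A point of $\ol{A(K)}^\infty$ all of whose components lie in $\Sigma$ is the image of a point of $\Sigma(K)$.
\end{thm}

Finally we record a standard consequence of descent.

\begin{lem}\label{lift}
Let $\pi\colon Y\to X$ be a finite \'etale Galois cover of varieties over a number field $K$, with constant group $G$. Let $y,y'\in Y(K)$, and suppose that $\pr_\infty\xi_w(\pi y,\pi y')\in\ol{X(K)}^\infty$. Then there are elements $\sigma_u\in G$, indexed by the finite places of $K$, such that the point $\eta$ with
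\[
\eta_w=\sigma_wy',\qquad \eta_u=\sigma_uy\quad(u\neq w)
\]
lies in $\ol{Y(K)}^\infty$.
\end{lem}

\begin{proof}
Let $x_n\in X(K)$ converge to the given point. The $G$-torsors $\pi^{-1}(x_n)$ are unramified outside a fixed finite set of places. By Hermite's theorem we may pass to a subsequence on which they are all isomorphic. This torsor is trivial at every finite place, since the class of the fibre is locally constant and the limit lifts to $Y$. By Chebotarev's theorem it is trivial. So the $x_n$ lift to $Y(K)$. By compactness the lifts have a limit point, and it has the stated form.
\end{proof}

\section{Brauer equivalence in the fibres of the Albanese map}\label{albanese}

In this section $X$ is a prepared variety with good reduction over a $p$-adic field $F$. We show that for adjacent points, Brauer equivalence amounts to finitely many conditions. We then study how these conditions change with the field.

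\begin{lem}\label{tame}
Let $x,x'\in X(F)$ be adjacent. Then $\beta(x)=\beta(x')$ for every $\beta\in\br_1X$, and for every $\beta\in\br X$ of order prime to $p$.
\end{lem}

\begin{proof}
The group $\br_1X/\br F$ embeds in
\[
\Ho^1(F,\Pic\ol X)=\Ho^1(F,\Pic^0\ol X)\oplus\Ho^1(F,\Lambda).
\]
Elements of the first summand lift to $a^*\br_1A$. Elements of the second lift to cup products with $\tau$, by \cite[Theorem 4.1.1]{Sk01}. This proves the first claim.

Let $\beta$ have order $n$ prime to $p$, and let $\mathcal X$ be a smooth proper model of $X$ with special fibre $\mathcal X_s$. By proper base change, the residue of $\beta$ in $\Ho^1(\mathcal X_s,\Z/n)$ lifts to some $\chi\in\Ho^1(\mathcal X,\Z/n)$. Let $\varpi$ be a uniformizer of $F$. By purity, $\beta$ differs from $\pm(\varpi)\cup\chi\in\br_1X$ by an element of $\br\mathcal X$. Such an element vanishes on $X(F)=\mathcal X(\Oh_F)$.
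\end{proof}

\begin{prop}\label{divisible}
Let $x,x'\in X(F)$ satisfy $a(x)=a(x')$. Then $\beta(x)=\beta(x')$ for every $\beta$ in the maximal divisible subgroup of $(\br X)\{p\}$.
\end{prop}

\begin{proof}
For curves, $x$ and $x'$ are linearly equivalent and there is nothing to prove. Assume $\dim X\geq2$. The groups $\Ho^2(X,\mu_{p^n})$ are finite, so $\Ho^2(X,\Z_p(1))$ surjects onto $T_p\br X$. The group $\Ho^2(F,\Z_p(1))=\Z_p$ is torsion free. It is therefore enough to show that $\alpha(x)=\alpha(x')$ for every class $\alpha$ in the continuous cohomology group $\Ho^2(X,\Q_p(1))$.

Choose a smooth complete intersection curve $C\subseteq X$ through $x$ and $x'$, with Jacobian $J$. Subtract from $\alpha$ a constant class and a $\Q_p$-multiple of the hyperplane class. This does not change $\alpha(x')-\alpha(x)$, and it lets us assume that $\alpha(x)=0$ and that $\alpha$ vanishes on $\ol C$. Then $\alpha|_C$ defines a class
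\[
e\in\Ho^1(F,\Ho^1(\ol C,\Q_p(1))).
\]
Up to sign, $\alpha(x')-\alpha(x)$ is the Tate pairing of $e$ with the Kummer class of $c=[x']-[x]\in J(F)$; see \cite{Lic}.

Let $P$ be the identity component of $\ker(J\to A)$. A nonzero multiple of $c$ lies in $P(F)$. Hence the pairing depends only on the image $\ol e$ of $e$ in $\Ho^1(F,V_pP^\vee)$, where
\[
V_pP^\vee=\Ho^1(\ol C,\Q_p(1))/\Ho^1(\ol X,\Q_p(1)).
\]
Consider the exact sequence
\[
0\to V_pP^\vee\to\Ho^2_c(\ol X\setminus\ol C,\Q_p(1))\to\Ho^2(\ol X,\Q_p(1))\to\Ho^2(\ol C,\Q_p(1)).
\]
The image of $\alpha$ in $\Ho^2(\ol X,\Q_p(1))$ is Galois invariant and is killed by the last map. Pulling back along it gives an extension of $\Q_p$ by $V_pP^\vee$. The class of this extension is $\pm\ol e$, by the compatibility of the Hochschild-Serre spectral sequence with connecting maps \cite[Lemma 9.5]{Jan}.

The representation $\Ho^2_c(\ol X\setminus\ol C,\Q_p(1))$ is de Rham, being a twist of the dual of a cohomology group of $\ol X\setminus\ol C$ \cite{Bei}. Thus $\ol e\in\Ho^1_g(F,V_pP^\vee)$. By \cite[Example 3.11]{BK}, this group is the Kummer image of $P^\vee(F)\otimes\Q$. By Tate duality it is orthogonal to the Kummer image of $P(F)$, which finishes the proof.
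\end{proof}

Write $(\br X)\{p\}$ as the direct sum of a divisible group and a finite group $B_F$. The two results above give the following.

\begin{cor}\label{finite}
Two adjacent points of $X(F)$ are Brauer equivalent over $F$ if and only if every element of the finite group $B_F$ takes the same value on them.
\end{cor}

\begin{lem}\label{change}
\begin{enumerate}
\item[(a)] For all sufficiently large primes $N$, we have
\[
(\br X_{F_N})\{p\}\subseteq\res\bigl((\br X)\{p\}\bigr)+\br_1X_{F_N}.
\]
\item[(b)] Any two adjacent points $x,x'\in X(F)$ become Brauer equivalent over a finite extension of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L/F$ be the Galois extension cut out by the action of $\Gamma_F$ on $(\br\ol X)\{p\}$, and put $I=(\br\ol X)\{p\}^{\Gamma_F}$. The group $\Gal(L/F)$ is a compact $p$-adic Lie group. Suppose that $F'/F$ is finite and $F'\cap L=F$. Then the image $\ol\beta\in\br\ol X$ of any $\beta\in(\br X_{F'})\{p\}$ lies in $I$, and
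\begin{equation}\label{cores}
\ol{\cores\beta}=[F':F]\,\ol\beta .
\end{equation}

(a) The group $\Gal(L/F)$ has an open pro-$p$ subgroup. So $F_N\cap L=F$ for large primes $N$. By \eqref{cores}, the class $N\beta-\res\cores\beta$ is algebraic, and $N$ is prime to $p$.

(b) There is an integer $r$ such that every closed subgroup of $\Gal(L/F)$ is topologically generated by $r$ elements. Enlarge $F$ so that $\mu_p\subseteq F$ and $[F:\Q_p]>r$. By Kummer theory, every finite extension $F'$ of $F$ then has a cyclic extension of degree $p$ not contained in $LF'$. Hence for every $m$ there is an extension $F'/F$ of degree $p^m$ with $F'\cap L=F$.

The image $I_0$ of $(\br X)\{p\}$ has finite index in $I$, because the cokernel of $\br X\to(\br\ol X)^{\Gamma_F}$ is finite \cite[Th\'eor\`eme 2.1]{CTS}. The homomorphism $\beta\mapsto\beta(x')-\beta(x)$ factors through $I_0$ by Lemma \ref{tame}, and it has finite image by Proposition \ref{divisible}. Choose $m$ such that its kernel in $I_0$ contains $p^mI$, and take $F'$ as above. For $\beta\in(\br X_{F'})\{p\}$, formula \eqref{cores} shows that $\cores\beta$ takes the same value at $x$ and $x'$. Hence so does $\beta$. Classes of order prime to $p$ are covered by Lemma \ref{tame}.
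\end{proof}

\section{Evaluation of Brauer classes on a polydisc}\label{disc}

Let $Z$ be a variety of dimension $d\geq1$ over a $p$-adic field $F\subseteq\Cp$, and let $z_0\in Z(F)$. We make no assumption on the reduction of $Z$. By smoothening \cite[Theorem 3.1/3]{BLR}, there is a smooth affine $\Oh_F$-scheme $\mathcal Z$ whose generic fibre is open in $Z$, with $z_0\in\mathcal Z(\Oh_F)$. After shrinking $\mathcal Z$, there is an \'etale map $u\colon\mathcal Z\to\mathbf A^d$ with $u(z_0)=0$, such that the reduction of $z_0$ is the only point of the special fibre above the origin. Then $u$ identifies the residue class of $z_0$ with the open unit polydisc.

Let $\U$ be the pullback of $\mathcal Z$ along $\mathbf A^d\to\mathbf A^d$, $t\mapsto u=pt$. It is smooth over $\Oh_F$, with generic fibre $\mathcal Z_F$ and special fibre an affine space. For every finite extension $F'/F$, the coordinates $t$ identify $\U(\Oh_{F'})$ with $\Oh_{F'}^d$. When $F$ is replaced by a finite extension, we use the base change of $\U$.

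The next proposition replaces a zero-cycle by a single point. It is a local counterpart of a device familiar from Salberger's work on zero-cycles \cite{Sal}. What matters here is that the field of the point can be prescribed.

\begin{prop}\label{merge}
Let $B\subseteq\br Z$ be a finite subgroup whose elements vanish at $z_0$. For $F'/F$ finite and $z\in\U(\Oh_{F'})$, define $\ev(z)\in B^*$ by $\beta\mapsto\inv_{F'}\beta(z)$. Let $E\subseteq B^*$ be the subgroup generated by all these characters. Then for all sufficiently large $N$ we have
\[
E=\{\ev(z)\mid z\in\U(\Oh_{F_N})\}.
\]
\end{prop}

\begin{proof}
Let $n$ be the exponent of $B$. Since $E$ is finite, it suffices to treat one element, which we can write as $\sum_{i=1}^m\ev(z_i)$ with $z_i\in\U(\Oh_{L_i})$ and $L_i/F$ finite. Replacing $L_i$ by an unramified extension of degree $\equiv1\pmod n$ does not change $\ev(z_i)$. So we may assume that the residue degrees of the $L_i/F$ are distinct and greater than $1$.

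Write $\Oh_{L_i}=\Oh_F[\theta_i]$, and let $P_i$ be the minimal polynomial of $\theta_i$. The reduction of $P_i$ is a power of an irreducible polynomial whose degree is the residue degree of $L_i/F$. Hence $T,P_1,\dots,P_m$ are pairwise comaximal in $\Oh_F[T]$. By the Chinese Remainder Theorem there is $\varphi\in\Oh_F[T]^d$ with
\[
\varphi(0)=0,\qquad\varphi(\theta_i)=t(z_i).
\]
Choose radii $1<\rho'<\rho$ in $p^{\Q}$ such that $|p\varphi(T)|<1$ for $|T|\leq\rho$. The pullback of $\mathcal Z_F$ along $T\mapsto p\varphi(T)$ is \'etale over $\mathbf A^1_F$, and it has an analytic section over the open disc $D=\{|T|<\rho\}$. Let $C$ be the smooth projective model of the component containing this section. Then $D$ is an open subspace of $C^{\mathrm{an}}$. There is a morphism $C\to Z$ sending the points $0$ and $\theta_i$ of $D$ to $z_0$ and $z_i$.

Put $P=\prod_iP_i$ and $r=\deg P$. Choose $l$ so large that the binomial series for $(1+h)^{1/n}$ converges for $|h|\leq(\rho')^{-l}$. For all large $N$ there is a monic $Q\in\Oh_F[T]$ of degree $N$, with irreducible reduction, such that
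\[
\deg(Q-T^{N-r}P)\leq N-l.
\]
Indeed, after reversing the coefficients this is Dirichlet's theorem modulo $T^l$ over the residue field \cite[Theorem 4.8]{Ros}.

Consider the function $H=Q/(T^{N-r}P)$ on $D$. Its divisor $\mathfrak d$ is supported in $\{|T|\leq1\}$, and we regard it as a divisor on $C$. On the annulus $\rho'<|T|<\rho$ we have $|H-1|\leq(\rho')^{-l}$, so there $H$ is the $n$-th power of a unit. The curve $C^{\mathrm{an}}$ is covered by $D$ and the complement of $\{|T|\leq\rho'\}$, and these meet in the annulus. The line bundle $\Oh(\mathfrak d)$ is obtained by gluing the trivial bundles on the two pieces by means of $H$. It is therefore an $n$-th power, and by GAGA the class of $\mathfrak d$ lies in $n\Pic C$.

It follows that $\mathfrak d$ pairs trivially with the pullback of $B$ to $C$. A root of $Q$ gives a point $z\in\U(\Oh_{F_N})$, and we obtain
\[
\ev(z)=\sum_i\ev(z_i)+(N-r)\ev(z_0)=\sum_i\ev(z_i).\qedhere
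\]
\end{proof}

Let $R=\Cp\langle s_1,\dots,s_d\rangle$. The substitution $t=ps$ defines a morphism
\[
\iota\colon\Spec R\to\ol Z,
\]
which corresponds to the inclusion of the closed polydisc $\{|u|\leq|p|^2\}$ in $Z_{\Cp}^{\mathrm{an}}$. It does not change when $F$ is replaced by a finite extension.

\begin{lem}\label{small}
\begin{enumerate}
\item[(a)] If $\beta\in\br Z$ vanishes on $\U(\Oh_{F'})$ for every finite extension $F'/F$, then $\iota^*\beta=0$ in $\br R$.
\item[(b)] Let $\alpha\in\Ho^2(\ol Z,\Z_p(1))$. Suppose that for every $n$ the image of $\alpha\bmod p^n$ in $\br\ol Z$ is killed by $\iota^*$. Then $\HT(\alpha)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Theorem \ref{BN}, we have $\beta\in\br\U$. The map $\Spec R\to\U$ factors through the spectrum of the completed local ring $\Oh_F[[t]]$. This ring has a finite residue field, so its Brauer group is zero.

(b) Let $V$ be the polydisc with ring $R$. Since $\Pic R=0$, the group $\Ho^2(R,\mu_{p^n})$ embeds in $\br R$. So $\alpha$ vanishes in $\Ho^2(V,\mu_{p^n})$ for every $n$. The groups $\Ho^1(V,\mu_{p^n})=R^\times/R^{\times p^n}$ have surjective transition maps, so their $\varprojlim^1$ is zero. Hence $\alpha$ vanishes in $\Ho^2_{\text{pro\'et}}(V,\widehat\Z_p(1))$. By functoriality the form $\HT(\alpha)$ vanishes on $V$, and so it vanishes identically.
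\end{proof}

\section{Varieties whose \'etale covers carry new $2$-forms}\label{covers}

Let $X$ be a variety over a number field $k$, with Albanese morphism $a\colon\ol X\to\ol A$. Throughout this section we consider the following data over $\ol k$:
\begin{itemize}
\item a connected finite \'etale Galois cover $\pi\colon Y\to\ol X$, with group $G$;
\item a variety $Z$ with two morphisms $f,g\colon Z\to Y$ such that $a\pi f=a\pi g$.
\end{itemize}
Write $\Delta=g^*-f^*$, on forms and on cohomology. For $\eps\in\{0,1\}$ we consider the condition
\begin{equation}
\Delta\Omega(Y)\not\subseteq\Delta\pi^*\Omega(\ol X)+\eps f^*\Omega(Y).\tag{$*_\eps$}
\end{equation}

Enlarge $k$ so that $X$ is prepared. Replace $Z$ by a connected finite \'etale cover on which $(\pi f)^*\tau=(\pi g)^*\tau$. This does not affect $(*_\eps)$. Enlarging $k$ again, we may assume that all the data and this equality are defined over $k$, that $G$ is constant, and that there is a point $z_0\in Z(k)$. We keep the letters $Y$ and $Z$ for the varieties over $k$. Then $\pi f(z)$ and $\pi g(z)$ are adjacent for every point $z$ of $Z$ over any extension of $k$.

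\subsection{Points which are equivalent on $X$ but not on $Y$}

\begin{prop}\label{key}
Suppose that $(*_\eps)$ holds, and let $v$ be a finite place of good reduction for $X$. Then there are a totally imaginary finite extension $K/k$, a place $w$ above $v$, a point $z\in Z(K)$ and a class $\beta\in\br Y_K$ such that $y=f(z)$ and $y'=g(z)$ have the following properties:
\begin{enumerate}
\item[(i)] $\pi y$ and $\pi y'$ are Brauer equivalent over $K_w$;
\item[(ii)] $\beta(y')\neq\beta(y)$ in $\br K_w$;
\item[(iii)] if $\eps=1$, then $\beta(\sigma y)=0$ in $\br K$ for all $\sigma\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ be the residue characteristic of $v$, and fix an embedding $\ol k\subseteq\Cp$ inducing $v$. Choose $\U$ and $\iota$ as in \S\ref{disc} for the point $z_0$ of $Z_{k_v}$.

\emph{Step 1: the choice of the Brauer class.} We claim that there is $\ol\beta\in(\br\ol Y)\{p\}$ with
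\begin{equation}\label{new}
\iota^*\Delta\ol\beta\notin\iota^*\Bigl(\Delta\pi^*(\br\ol X)\{p\}+\eps f^*(\br\ol Y)\{p\}\Bigr).
\end{equation}
Suppose not. Let $M$ be the kernel of the map
\[
(\br\ol Y\oplus\br\ol X\oplus\br\ol Y)\{p\}\to\br R,\qquad
(\beta_1,\beta_2,\beta_3)\mapsto\iota^*(\Delta\beta_1+\Delta\pi^*\beta_2+\eps f^*\beta_3).
\]
Then the first projection $M\to(\br\ol Y)\{p\}$ is surjective. Both groups are cofinitely generated, so $V_pM\to V_p\br\ol Y$ is surjective too. Recall also that $\Ho^2(-,\Z_p(1))\to T_p\br(-)$ is surjective for $\ol X$ and $\ol Y$.

Let $\alpha_1\in\Ho^2(\ol Y,\Z_p(1))$. By these surjections there are $c\geq0$, $\alpha_2\in\Ho^2(\ol X,\Z_p(1))$ and $\alpha_3\in\Ho^2(\ol Y,\Z_p(1))$ such that $(p^c\alpha_1,\alpha_2,\alpha_3)$ maps into $T_pM$. Lemma \ref{small}(b) gives
\[
p^c\Delta\HT(\alpha_1)+\Delta\pi^*\HT(\alpha_2)+\eps f^*\HT(\alpha_3)=0.
\]
The forms $\HT(\alpha_1)$ span $\Omega(Y_{\Cp})$ by Theorem \ref{HT}. This contradicts $(*_\eps)$ and proves the claim.

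\emph{Step 2: a local point.} Choose a finite extension $K_0/k$, with completion $F\subseteq\Cp$, so large that
\begin{itemize}
\item $\ol\beta$ comes from a class $\beta\in(\br Y_{K_0})\{p\}$ which vanishes at $g(z_0)$ and at all the points $\sigma f(z_0)$;
\item $\pi f(z_0)$ and $\pi g(z_0)$ are Brauer equivalent over $F$.
\end{itemize}
The second requirement can be met by Lemma \ref{change}(b). With $B_F\subseteq\br X_F$ as in Corollary \ref{finite}, define subgroups of $\br Z_F$ by
\[
B_1=\Delta\pi^*B_F+\eps\sum_{\sigma\in G}\Z\, f^*\sigma^*\beta,\qquad B=B_1+\Z\,\Delta\beta.
\]
They are finite, and their elements vanish at $z_0$. Let $E\subseteq B^*$ be as in Proposition \ref{merge}, and let $E^\perp\subseteq B$ be its annihilator. By Lemma \ref{small}(a), the group $E^\perp$ is killed by $\iota^*$. So \eqref{new} gives
\[
\Delta\beta\notin B_1+E^\perp=(B_1^\perp\cap E)^\perp .
\]
Thus some element of $E$ vanishes on $B_1$ but not on $\Delta\beta$. By Proposition \ref{merge} it equals $\ev(z)$ for some $z\in Z(F_N)$, where $N$ is a prime so large that Lemma \ref{change}(a) applies.

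The points $\pi f(z)$ and $\pi g(z)$ of $X(F_N)$ are adjacent, and the elements of $B_F$ agree on them. The restrictions of the divisible elements of $(\br X_F)\{p\}$ agree on them too, by Proposition \ref{divisible} over $F_N$. By Lemmas \ref{change}(a) and \ref{tame}, the two points are Brauer equivalent over $F_N$. Moreover $\beta(g(z))\neq\beta(f(z))$. If $\eps=1$, we also have $\beta(\sigma f(z))=0$ in $\br F_N$ for all $\sigma$.

\emph{Step 3: a global point.} These properties of $z$ define an open subset of $Z(F_N)$. For Brauer equivalence this follows from Corollary \ref{finite} over $F_N$. Points defined over $F_N\cap\ol k$ are dense in $Z(F_N)$. So we may assume that $z\in Z(K)$, where $K$ is a finite extension of $K_0$ which is dense in $F_N$. Let $w$ be the corresponding place. Then (i) and (ii) hold.

If $\eps=1$, let $n$ be an even integer killing all the classes $\beta(\sigma y)\in\br K$. Let $\Sigma$ be a nonempty finite set of finite places which does not contain $w$ and contains every finite place where one of these classes is nonzero. This is possible because the classes vanish at $w$. If $\eps=0$, take $n=2$ and let $\Sigma$ consist of one finite place other than $w$.

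By weak approximation and Krasner's lemma, there is a totally imaginary extension of $K$ of degree $n$ in which $w$ splits completely and which has local degree $n$ at each place of $\Sigma$. Replace $K$ by this extension and $w$ by a place above it. Then (i) and (ii) still hold, and (iii) holds as well.
\end{proof}

\subsection{Adelic points which cannot be approximated}

When an adelic point is lifted to $Y$, there is an independent choice of deck transformation at each place. Property (iii) makes these choices harmless. For covers pulled back from the Albanese variety we can do without (iii). For $m\geq1$ put
\[
X_m=\{(x,b)\in\ol X\times\ol A\mid a(x)=mb\}.
\]
This is a Galois cover of $\ol X$ with group $\ol A[m]$. It is connected because $a$ is surjective on fundamental groups. We write $b\colon X_m\to\ol A$ for the second projection.

\begin{thm}\label{criterion}
The variety $X$ is defective in each of the following cases:
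\begin{enumerate}
\item[(a)] condition $(*_1)$ holds;
\item[(b)] $Y=X_m$ for some $m$, we have $bf=bg$, and condition $(*_0)$ holds.
\end{enumerate}
\end{thm}

\begin{proof}
Take $K,w,y,y'$ and $\beta$ from Proposition \ref{key}. By (i), the point $\xi_w(\pi y,\pi y')$ lies in $X(\A_K)^{\br}$. Suppose that its projection lies in $\ol{X(K)}^\infty$, and let $(\sigma_u)$ and $\eta\in\ol{Y(K)}^\infty$ be as in Lemma \ref{lift}. Since $K$ is totally imaginary, we have
\begin{equation}\label{reciprocity}
\sum_{u\nmid\infty}\inv_u\beta'(\eta_u)=0\qquad\text{for all }\beta'\in\br Y_K.
\end{equation}
Take $\beta'=(\sigma_w^{-1})^*\beta$, so that $\beta'(\eta_w)=\beta(y')$ and $\beta'(\eta_u)=\beta(\sigma_w^{-1}\sigma_uy)$ for $u\neq w$.

In case (a), the terms of \eqref{reciprocity} with $u\neq w$ vanish by (iii). The term at $w$ is nonzero by (ii) and (iii). This is a contradiction.

In case (b), we have $b(y')=b(y)$. So $(\sigma_u)_u=b(\eta)-b(y)$ is a point of $\ol{A(K)}^\infty$ with all components in $A[m]$. By Theorem \ref{Stoll} all the $\sigma_u$ are equal. By reciprocity for $\beta(y)$, the sum in \eqref{reciprocity} is then $\inv_w\beta(y')-\inv_w\beta(y)$. This contradicts (ii).
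\end{proof}

We can now prove Theorem \ref{intro2}.

\begin{thm}\label{forms}
Let $X$ be a variety over a number field. Suppose that some connected finite \'etale cover $\pi\colon Y\to\ol X$ carries a form $\omega\in\Omega(Y)$ such that $\omega-\pi^*\omega_0$ is not horizontal for any $\omega_0\in\Omega(\ol X)$. Then $X$ is defective.
\end{thm}

\begin{proof}
Passing to the Galois closure preserves the hypothesis, so we assume that $\pi$ is Galois. Choose a dense open subset $U\subseteq Y$ on which $a\pi$ is a smooth morphism to the smooth locus $W$ of $a(\ol X)$. Then $U\times_WU$ is smooth, and the diagonal lies in one of its components. Let $Z$ be a smooth projective compactification of this component, chosen so that the two projections extend to morphisms $f,g\colon Z\to Y$.

By Theorem \ref{criterion}(a) it suffices to check $(*_1)$. Suppose that it fails. Then
\[
\Delta\omega=\Delta\pi^*\omega_0+f^*\omega_1
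\]
for some $\omega_0\in\Omega(\ol X)$ and $\omega_1\in\Omega(Y)$. Pulling back to the diagonal gives $\omega_1=0$. So the form $\theta=\omega-\pi^*\omega_0$ satisfies $g^*\theta=f^*\theta$.

Let $\nu$ and $\nu'$ be tangent vectors at a point of $U$, with $\nu\in\ker d(a\pi)$. Then $(0,\nu)$ and $(\nu',\nu')$ are tangent to $Z$ at the corresponding point of the diagonal. Evaluating $g^*\theta=f^*\theta$ on them gives $\theta(\nu,\nu')=0$. Thus $\theta$ is horizontal, contrary to the hypothesis.
\end{proof}

\section{The classification of surfaces}\label{classification}

For a surface $V$ we write $q(V)=h^1(\Oh_V)$, $p_g(V)=\dim\Omega(V)$ and $\chi(V)=1-q(V)+p_g(V)$. We need the following consequence of the Enriques-Kodaira classification (see \cite[Chapters V and VI]{BHPV}).

\begin{lem}\label{EK}
Let $V$ be a surface over $\ol k$ which is not birationally ruled. Then $\chi(V)\geq0$. If $\chi(V)=0$, then either $V$ is birational to an abelian or a bielliptic surface, or some finite \'etale cover of $V$ is fibred over a curve of genus at least $2$.
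\end{lem}

\begin{proof}
We may assume that $V$ is minimal. The inequality is standard, and it is strict for K3 surfaces, Enriques surfaces and surfaces of general type. It remains to treat an elliptic surface of Kodaira dimension $1$ with $\chi=0$. Its Euler number is zero, so its only singular fibres are multiples $m_iE_i$ of smooth curves. If the base has genus $h$, the canonical bundle formula gives $2h-2+\sum(1-1/m_i)>0$. The base is thus a hyperbolic orbifold, and it has a finite orbifold \'etale cover by a curve of genus at least $2$. The normalized base change to this curve is \'etale over $V$.
\end{proof}

\begin{thm}\label{surfaces}
Let $X$ be a surface over a number field $k$. Suppose that $\ol X$ is neither simply connected nor birationally ruled, and that its Albanese morphism $a$ is not birational onto its image. Then $X$ is defective.
\end{thm}

\begin{proof}
We distinguish three cases. In the last two, $a$ is generically finite of degree $\delta\geq2$ onto its image.

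\emph{Case 1: $\dim a(\ol X)\leq1$.} A $2$-form on a surface which has a nonzero kernel at a general point is zero. So there are no nonzero horizontal forms. By Theorem \ref{forms}, it suffices to find a connected finite \'etale cover $Y$ with $p_g(Y)>p_g(X)$.

If $\chi(X)>0$, any cover of degree $n\geq2$ will do, since
\[
p_g(Y)=n\chi(X)-1+q(Y)>\chi(X)-1+q(X)=p_g(X).
\]
If $\chi(X)=0$, then $p_g=q-1$ on every cover, and we need a cover with larger $q$. The surface $\ol X$ is not birational to an abelian surface, as $\dim a(\ol X)\leq1$. A bielliptic surface has $q=1$ and is covered by an abelian surface. In the remaining case of Lemma \ref{EK}, \'etale covers of the base curve give covers with arbitrarily large $q$.

\emph{Case 2: $\dim a(\ol X)=2$, $q(X)=2$ and $\chi(X)>0$.} Let $Y=X_m$. It has degree $m^4$ over $\ol X$, so
\[
p_g(Y)=m^4\chi(X)-1+q(Y)\geq m^4+1.
\]
The morphism $b\colon Y\to\ol A$ is surjective and generically finite of degree $\delta$. Let $Z_1,\dots,Z_r$ be resolutions of the components of $Y\times_{\ol A}Y$ which dominate $\ol A$, so that $r\leq\delta$. Let $\Delta_i\colon\Omega(Y)\to\Omega(Z_i)$ be the difference of the two pullbacks.

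A form killed by every $\Delta_i$ descends to a rational $2$-form on $\ol A$. This form is $1/\delta$ times the trace of the given one, so it is regular. Hence $\bigcap_i\ker\Delta_i$ has dimension $1$, and some $\Delta_i$ has rank at least $m^4/\delta$. For large $m$ this exceeds $p_g(X)$, so $Z_i$ satisfies $(*_0)$. We conclude by Theorem \ref{criterion}(b).

\emph{Case 3: $\dim a(\ol X)=2$, and $q(X)\geq3$ or $\chi(X)=0$.} We first check that $X(K)$ is not Zariski dense for any finite extension $K/k$. If $q(X)\geq3$, then $a(\ol X)$ is not a translate of an abelian subvariety, and we apply Faltings' theorem \cite{Fal}. If $\chi(X)=0$, then $\ol X$ is birational neither to an abelian surface (as $\delta\geq2$) nor to a bielliptic surface (as $q(X)\geq2$). We then use Lemma \ref{EK}, the Chevalley-Weil theorem, and Faltings' theorem for curves.

Let $v$ be a finite place of good reduction. Choose distinct points $x,x'\in X(\ol k)$ in the same finite fibre of $a$. They become adjacent over a finite extension of $k$. By Lemma \ref{change}(b), there are a totally imaginary finite extension $K/k$ and a place $w$ above $v$ such that $x$ and $x'$ lie in $X(K)$ and are Brauer equivalent over $K_w$. So $\xi_w(x,x')\in X(\A_K)^{\br}$.

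Suppose that a sequence $x_n\in X(K)$ converges to $\pr_\infty\xi_w(x,x')$. It has no constant subsequence, since $x\neq x'$. As $X(K)$ is not dense, we may assume that the $x_n$ are distinct smooth points of an irreducible curve in $X_K$. This curve contains $x$, so it is not contracted by $a$. Its normalization $C$ therefore has positive genus and infinitely many rational points. By Faltings' theorem $C$ is an elliptic curve.

A subsequence of the $x_n$ converges to a point of $\ol{C(K)}^\infty$. All components of this point lie in the finite preimage of $\{x,x'\}$. By Theorem \ref{Stoll} it is a rational point. Its image in $X$ is then equal to both $x$ and $x'$, a contradiction.
\end{proof}

\section{The limits of the method}

The hypothesis on $2$-forms cannot be dropped from Proposition \ref{key}. When the universal cover is finite and has no new $2$-form, points with properties (i) and (ii) exist above only finitely many places.

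\begin{prop}
Let $\pi\colon Y\to X$ be a finite \'etale Galois cover of varieties over a number field $k$, with constant group $G$. Suppose that $Y$ is prepared, that $\ol Y$ is simply connected, and that $\Omega(Y)=\pi^*\Omega(X)$. Then for all but finitely many places $v$ and every finite extension $F/k_v$, two points of $Y(F)$ are Brauer equivalent if and only if their images in $X(F)$ are.
\end{prop}

\begin{proof}
Embed $k$ in $\mathbb C$. Let $v$ be a finite place of good reduction for $Y$ whose residue characteristic $p$ divides neither $|G|$ nor the order of the torsion in $\Ho^3(Y(\mathbb C),\Z)$. We have $\br_1Y_F=\br F$, and any two points of $Y(F)$ are adjacent. By Lemma \ref{tame}, only the $p$-primary classes matter.

For $\sigma\in G$ and $c\in\Ho^2(Y(\mathbb C),\Z)$, the class $\sigma^*c-c$ has type $(1,1)$. So $G$ acts trivially on
\[
(\br\ol Y)\{p\}=\bigl(\Ho^2(Y(\mathbb C),\Z)/\NS\ol Y\bigr)\otimes\Q_p/\Z_p.
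\]
Hence for $\beta\in(\br Y_F)\{p\}$ the class $|G|\beta-\pi^*\cores_{Y/X}\beta$ is constant. Thus $\beta\in\pi^*\br X_F+\br F$. This proves one implication, and the other is clear.
\end{proof}

Theorems \ref{intro1} and \ref{intro2} give necessary conditions only. A simply connected surface of general type is in case (a) of Theorem \ref{intro1}. The Bombieri-Lang conjecture leads one to expect that it violates (BM) over large fields, but \'etale covers cannot detect this. Our counterexamples have rational points, so they concern approximation and not the Hasse principle. Finally, the field $K$ is produced by the proof. We do not know whether a defective variety violates (BM) over every sufficiently large number field.

\begin{thebibliography}{BBMPV}

\bibitem[APN]{APN} E. Ambrosi, R. Newton and M. Pagano, \emph{Wild Brauer classes via prismatic cohomology}, arXiv:2509.22025.

\bibitem[BBMPV]{BBMPV} F. Balestrieri, J. Berg, M. Manes, J. Park and B. Viray, \emph{Insufficiency of the Brauer-Manin obstruction for Enriques surfaces}, arXiv:1501.04974.

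\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bei]{Bei} A. Beilinson, \emph{$p$-adic periods and derived de Rham cohomology}, J. Amer. Math. Soc. 25 (2012).

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, in The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BN]{BN} M. Bright and R. Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. 234 (2023).

\bibitem[\v Ces]{Ces} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).

\bibitem[CTPS]{CTPS} J.-L. Colliot-Th\'el\`ene, A. P\'al and A. N. Skorobogatov, \emph{Pathologies of the Brauer-Manin obstruction}, Math. Z. 282 (2016).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Descente galoisienne sur le groupe de Brauer}, J. reine angew. Math. 682 (2013).

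\bibitem[CTX]{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer-Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. 145 (2009).

\bibitem[Dem]{Dem} C. Demarche, \emph{Obstructions de Brauer-Manin enti\`eres sur les espaces homog\`enes \`a stabilisateurs finis nilpotents}, Bull. Soc. Math. France 145 (2017).

\bibitem[dVZ]{dVZ} V. de Vries and H. Zhang, \emph{Description of the strong approximation locus using Brauer-Manin obstruction for homogeneous spaces with commutative stabilizers}, arXiv preprint, 2025.

\bibitem[Fal]{Fal} G. Faltings, \emph{The general case of S. Lang's conjecture}, in Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[Har]{Har} D. Harari, \emph{Weak approximation and non-abelian fundamental groups}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem[HS]{HS} D. Harari and A. N. Skorobogatov, \emph{Non-abelian descent and the arithmetic of Enriques surfaces}, Int. Math. Res. Not. (2005).

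\bibitem[Jan]{Jan} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem[Lic]{Lic} S. Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. 7 (1969).

\bibitem[Ros]{Ros} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.

\bibitem[SS]{SS} S. Saito and K. Sato, \emph{Zero-cycles on varieties over $p$-adic fields and Brauer groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Sal]{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. 91 (1988).

\bibitem[Sch]{Sch} P. Scholze, \emph{Perfectoid spaces: a survey}, in Current Developments in Mathematics 2012, International Press, 2013.

\bibitem[Sk99]{Sk99} A. N. Skorobogatov, \emph{Beyond the Manin obstruction}, Invent. Math. 135 (1999).

\bibitem[Sk01]{Sk01} A. N. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, 2001.

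\bibitem[Sto]{Sto} M. Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory 1 (2007).

\end{thebibliography}

\end{document}
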